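# Scaling limit of 1+1 dimensional last passage percolation with critical power-law tail

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study planar last passage percolation, the zero-temperature directed polymer, with i.i.d. nonnegative weights satisfying $\mathbb Q(\omega>u)\sim u^{-2}$. This is the critical tail at which the scaling limit of Hambly and Martin ceases to exist. We prove that the centered passage time, divided by $N(\log N)^{-1/4}$, converges in distribution, and that the limit is the same for all such weight laws. The limit is a renormalized version of the Poissonian energy–entropy variational problem of Dey–Zygouras and Berger–Torri, which diverges at this exponent. We construct it by removing the weights below $\delta$, subtracting the mean, and letting $\delta\to0$. The main ingredient is a truncation comparison, which shows that deleting a wide band of intermediate weights changes the passage time by an asymptotically deterministic amount.

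## 1. Introduction

### 1.1 Setup of the model

The sites of the model are the points $(i,x)\in\mathbb Z^2$ with $i+x$ even, and a path $S$ moves by steps $(1,\pm1)$. Each site carries a weight $\omega(i,x)$. We write $\mathbb Q$ and $\mathbb E$ for probability and expectation. The energy $H(S)$ is the sum of the weights on $S$, *both endpoints being omitted*. The passage time is
$$L(p,q)=\max_{S:\,p\to q}H(S),\qquad L_N=L((0,0),(N,0))\quad(N\text{ even}),$$
and a maximizer is called a geodesic. Up to two corner weights, $L_{2n}$ is the usual last passage time from $(0,0)$ to $(n,n)$. Our assumption is the following.

**(A)** The weights are i.i.d. and nonnegative, and $\mathbb Q(\omega>u)\sim u^{-2}$ as $u\to\infty$.

A tail $c_0u^{-2}$ reduces to (A) by rescaling the weights.

For tail exponents $\alpha<2$, Hambly and Martin [HM07] proved that $L_N/N^{2/\alpha}$ converges to the value of a variational problem over a Poisson process. For $\alpha>2$ the mean is linear, and the fluctuation exponents are predicted in [BBP07]. For polymers at weak coupling, Dey and Zygouras [DZ16] proposed a variational problem with a quadratic entropy, and Berger and Torri [BT19] proved convergence to it for $\alpha\in(1/2,2)$. For larger $\alpha$ the small weights make this problem infinite. Berger and Torri asked, for $\alpha>2$, how to define a recentered version and obtain it as a scaling limit.

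The divergence first appears at $\alpha=2$. Ganguly, Ginsburg and Nam [GGN24] initiated the study of this critical case. They proved a lower bound of order $N(\log N)^{3/4}/\log\log N$ and concentration at scale $N$. They left the fluctuation theory open, expecting a scale smaller than $N$ by a power of $\log N$. Baslingker, Spivak and Virág [BSV26] recently proved $\mathbb EL_N\asymp N(\log N)^{3/4}$. A Gaussian problem with the same critical scaling is studied in [OPW25, OP26], where the leading order and tightness are obtained and the possibility of removing the cutoff is raised. None of these works gives a limit law at criticality.

Here we determine the scaling limit under (A). Let $\Pi$ be a Poisson process of points $z=(t,x)\in\mathbb R^2$ with marks $w>0$, of intensity $w^{-3}\,dt\,dx\,dw$. For $p=(t,x)$ and $q=(t',x')$, write $p<q$ if $t<t'$, and set
$$|pq|=t'-t,\qquad \mathrm{Ent}(p,q)=\frac{(x'-x)^2}{2(t'-t)}.$$
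For $\delta>0$ define
$$T_\delta(p,q)=\sup\Big\{\sum_{j=1}^nw_j-\sum_{j=0}^n\mathrm{Ent}(z_j,z_{j+1})\Big\}.$$
The supremum is over $n\ge0$ and $p=z_0<\dots<z_{n+1}=q$ with $(z_j,w_j)\in\Pi$ and $w_j\ge\delta$ for $1\le j\le n$. Put $o=(0,0)$, $\mathbf e=(1,0)$ and $T_\delta=T_\delta(o,\mathbf e)$.

**Theorem 1.1.** *For all $p<q$, the limit*
$$\mathcal T(p,q)=\lim_{\delta\downarrow0}\big(T_\delta(p,q)-|pq|\,\mathbb ET_\delta\big)$$
*exists in $L^1(\mathbb Q)$. There is $\gamma\in(0,\infty)$ such that $\mathbb ET_\delta\sim\gamma\log(1/\delta)$. With $\mathcal T=\mathcal T(o,\mathbf e)$ and $t=|pq|$,*
$$\mathcal T(p,q)\overset d=t\,\mathcal T+\gamma t\log t-\mathrm{Ent}(p,q).$$
*Moreover, $\mathbb Q(\mathcal T>y)\ge cy^{-3/2}$ for $y\ge1$.*

**Theorem 1.2.** *Assume (A), and let $b_N=(\frac43\gamma\log N)^{1/4}$. Then*
$$\frac{b_N}{N}\big(L_N-\mathbb EL_N\big)\xrightarrow{d}\mathcal T .$$
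*More generally, for $p=(t,x)$ let $p_N$ be the site $(\lfloor Nt\rfloor,y)$ with $y\le xNb_N^{-2}<y+2$. The environments can be coupled with $\Pi$ so that, for all $p<q$,*
$$\frac{b_N}{N}\big(L(p_N,q_N)-|pq|\,\mathbb EL_N\big)\longrightarrow\mathcal T(p,q)\quad\text{in }L^1(\mathbb Q).$$

**Remark 1.3.** The limit has infinite variance, so it is neither Gaussian nor Tracy–Widom. Section 4 uses the fact that weights and durations scale alike, which is special to $\alpha=2$. We do not settle the question of [BT19] for $\alpha>2$.

### 1.2 Strategy of the proof

Our starting point is the truncation comparison of Cao and Rang [CR26], which builds on [DZ16]. There the weights are cut near the size of the largest weight in the region that the polymer explores. Paths are sorted into shells according to their range, and the entropy cost of each shell absorbs the removed weights. We adapt this scheme in three steps.

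First, a maximum over paths carries no entropy. Its role is taken by the curvature of the mean passage time, which is of order $(\log N)^{3/4}$. This fixes the truncation level at order $N(\log N)^{-1/4}$.

Second, we modify the environment by deleting a band of weights below that level. The weights under the band then produce only a deterministic parabola, and the modified passage time converges to $T_\delta$.

Third, we put the band back. Its contribution is much larger than the fluctuations, so we must show that it is deterministic. The difference between the two passage times, per unit time, lies asymptotically between two optimal constants. If these constants differed, we could improve one of them by forcing the geodesic through many short unbiased segments. This is an additive form of the argument of Gwynne and Miller [GM21] for the uniqueness of the Liouville quantum gravity metric.

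Let $G(t,x)=\mathbb EL((0,0),(t,x))$ and $g(t)=\mathbb EL_{2\lfloor t/2\rfloor}$, with $g=0$ on $[0,2)$. Both functions are superadditive. The a priori estimates use only the following condition.

**(B)** The weights are i.i.d. and nonnegative, $\mathbb Q(\omega>u)\le C_0u^{-2}$, and
$$C_0^{-1}t(\log t)^{3/4}\le g(t)\le C_0t(\log t)^{3/4}\qquad(t\ge2).$$

By [BSV26, Theorem 5], under (A) the mean passage time across an $n\times n$ box lies between two positive multiples of $n(\log n)^{3/4}$ for all $n\ge2$. Hence (A) implies (B).

Two lemmas, proved in the appendices, are used throughout. The first says that the mean passage time across a rectangle depends essentially only on its area.

**Lemma 1.4.** *Assume the upper bounds in (B). Let $N$ be large and $\lambda=\log N$. For a site $(t,x)$ with $0<t\le N$ and $|x|\le t$, put*
$$r=\max\{\sqrt{t^2-x^2},\,t/2\},\qquad E=C\big(|x|\log\lambda+t/\lambda+\lambda\sqrt N\big).$$
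*Then $G(t,x)\le g(r)+E$, and $G(t,x)\ge g(r)-E$ if $|x|\le t/2$. Also $g(t+2)-g(t)\le C\lambda$.*

For $u>0$, let $L^u$ be the passage time for the weights $\omega-\min\{\omega,\omega^2/u\}$. These vanish when $\omega\ge u$.

**Lemma 1.5.** *For independent, nonnegative, integrable weights and fixed endpoints,*
$$\mathbb E\,e^{(L^u-\mathbb EL)/u}\le e,\qquad \mathbb Q(L\le\mathbb EL^u-yu)\le e^{-y}.$$

### 1.3 Organization of the paper

Section 2 contains the a priori estimates. Section 3 gives the limit for the modified environment, and Section 4 compares it with the original one. The theorems are proved in Section 5.

We write $\|Y\|_*=\inf\{b:\mathbb Ee^{|Y|/b}\le2\}$. If $\mathbb Ee^{Y/b}\le A$, then $\|Y_+\|_*\le Cb\log(2+A)$. In particular, a maximum of $n$ variables costs a factor $C\log(2+n)$ in this norm.

We also use the Mecke formula [LP17, Theorem 4.4]. It says that the expectation of a sum over distinct points of $\Pi$ is the integral, against the intensity, of the expectation with those points added to $\Pi$.

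## 2. Comparing passage times with a parabola

In this section we assume (B). The integer $N$ is large, $\lambda=\log N$, and all constants and thresholds depend only on $C_0$ unless indicated. Put
$$\kappa=\kappa_N=\max_{t\le N}\frac{g(t)}t,\qquad s=\kappa^{-1/3},\qquad\sigma=\sigma_N=Ns,\qquad h=Ns^2 .$$
Thus $\kappa\asymp\lambda^{3/4}$, $Nh=\sigma^2$ and $\kappa h^2/N=\sigma$. Define
$$P(t,x)=\kappa\Big(t-\frac{x^2}{2t}\Big),\qquad \ell_v(t,x)=P(t,x)+\frac{\kappa(x-vt)^2}{2t}.$$
The function $\ell_v$ is linear.

Lemma 1.4 gives $G\le P+E$, because $r\le t-x^2/2t$. We bound $|x|$ by $|v|t+|x-vt|$ and apply Young's inequality. For $|v|\le\lambda^{-1/3}$ and $t\le N$ this yields
$$G(t,x)\le\ell_v(t,x)-\frac{\kappa(x-vt)^2}{4t}+Cst+C\lambda\sqrt N.\tag{2.1}$$

Fix sites $p=(0,0)$ and $q=(N,vN)$ with $|v|\le\lambda^{-1/3}$, and a level $w\ge\sigma$. For a path $S$ from $p$ to $q$, with sums over its interior sites, set
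$$\hat H=H(S)-P(q),\qquad V=\sum\min\{\omega,\omega^{3/2}w^{-1/2}\},\qquad B=\sum\omega\mathbf 1_{\{\omega>w\}}.$$
The range of the path is measured by
$$R=\max_{z\in S}\varrho(z),\qquad\varrho(t,x)=\frac{|x-vt|}{\sqrt{wN/\kappa}}.$$
Let $J$ be the least integer with $2^J\ge\lambda^2$, and let $u_j=4^{-j}w$.

The next two lemmas also hold for the weights $\omega\wedge w$, with the same $G$ and $P$, since these weights have smaller tails and smaller mean passage times.

### 2.1 The weights below the truncation level

**Lemma 2.1.** *For each $A>0$ and all large $N$, there is $Y$ with $\|Y\|_*\le C_Aw$ such that every path from $p$ to $q$ satisfies $\hat H+AV\le Y+C_AB$.*

*Proof.* We sum over chains of large weights, as in the insertion estimate of [BSV26]. For $u\in[u_J,w]$, let $n_u$ be the number of interior sites of $S$ with $\omega>u$, and let $U_u=\sum\min\{\omega,\omega^2/u\}$. Put
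$$Y_u=\max_S\,(\hat H-U_u+A'un_u),$$
where $A'$ will be chosen below.

If $z_1,\dots,z_k$ are the sites counted by $n_u$, with $z_0=p$ and $z_{k+1}=q$, then $H-U_u\le\sum_iL^u(z_i,z_{i+1})$. Hence
$$e^{Y_u/u}\le\sum_{k\ge0}\sum_{z_1<\dots<z_k}e^{A'k}\prod_{i=1}^k\mathbf 1_{\{\omega(z_i)>u\}}\prod_{i=0}^ke^{[L^u(z_i,z_{i+1})-\ell_v(z_{i+1}-z_i)]/u}.$$
The factors are independent. Apply Lemma 1.5 and (2.1), noting that $u\ge\lambda\sqrt N$.

For an increment of duration $t_i$, the resulting Gaussian factor has spatial sum at most $C\sqrt{ut_i/\kappa}$. We use this for the first $k$ increments and bound the last Gaussian factor by one. The product of those $k$ durations is at most $(N/k)^k$, and there are at most $N^k/k!$ choices of times. Therefore
$$\mathbb Ee^{Y_u/u}\le Ce^{C\sigma/u}\sum_{k\ge0}\Big(\frac{C_{A'}\sigma}{uk}\Big)^{3k/2}\le Ce^{C_{A'}\sigma/u}.$$
Thus $\|(Y_u)_+\|_*\le C_{A'}w$.

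Comparing the contributions of each single site gives
$$\sum_{j=0}^J2^{-j}U_{u_j}\le CV,\qquad V\le8\sum_{j=0}^J2^{-j}u_jn_{u_j}+B+\lambda^{-2}H.$$
Average the inequalities defining $Y_{u_j}$ with weights proportional to $2^{-j}$. We get
$$\hat H+(A'/16-C)V\le Y'+(A'/16)(B+\lambda^{-2}H),\qquad\|Y'\|_*\le C_{A'}w.$$
Finally, $\lambda^{-2}H\le\lambda^{-2}\hat H+\sigma$. Choose $A'=16(A+C)$ and move the term $\lambda^{-2}\hat H$ to the left. ∎

### 2.2 A multiscale cutting estimate

**Lemma 2.2.** *There is $Z$ with $\|Z\|_*\le Cw$ such that, for every path $S$ from $p$ to $q$ and every interior site $z\in S$,*
$$H(S)\le G(z)+G(q-z)+C(V+w+wR)+Z.$$

*Proof.* We consider only sites that lie on some path from $p$ to $q$. For $j<J$, let $\mathcal H_j$ consist of $p$, $q$ and the sites with $\omega>u_j$. Let $\mathcal H_J$ contain all sites. With $w_j=2^{-j}w$, put
$$Z_j=\max_{y<y'\text{ in }\mathcal H_j}\big[L^{w_j}(y,y')-G(y'-y)-w_j(\varrho(y)+\varrho(y'))\big].$$
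We have $\sum_ye^{-\varrho(y)}\le CN\sqrt{wN/\kappa}\le Cw^2$. So Lemma 1.5 gives $\mathbb Ee^{Z_j/w_j}\le C\,256^j$ for $j<J$, and $\mathbb Ee^{Z_J/w_J}\le CN^4$. Since $w_J\le w\lambda^{-2}$, the variable $Z=2\sum_j(Z_j)_+$ satisfies $\|Z\|_*\le Cw$.

Let $z_j$ be the last site of $\mathcal H_j$ on $S$ up to and including $z$, and let $z_{-1}=p$. Then $z_J=z$. For $j\ge1$, all weights on $S$ after $z_{j-1}$ and up to $z$ are at most $u_{j-1}$. Such weights satisfy $\omega^2/w_j\le2\omega^{3/2}w^{-1/2}$. For $j=0$, we use $\min\{\omega,\omega^2/w\}\le\min\{\omega,\omega^{3/2}w^{-1/2}\}$ instead.

Consequently, a nontrivial piece of $S$ from $z_{j-1}$ to $z_j$ has energy at most
$$G(z_j-z_{j-1})+Z_j+2w_jR$$
plus twice its contribution to $V$. The cutting sites other than $p$ have total weight at most $V+\sum_ju_j$. Treat the part of $S$ after $z$ symmetrically, and use the superadditivity of $G$. ∎

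### 2.3 The shell estimate

Let $L^+$ and $L^-$ be the passage times for the weights $\omega\wedge w$ and $\omega\mathbf 1_{\{\omega<\sigma/20\}}$, respectively.

**Proposition 2.3.**

*(a) $\kappa_N-\kappa_{N/2}\le Cs$ and $0\le\kappa N-g(N)\le C\sigma$.*

*(b) $\mathbb Q(|L(p,q)-P(q)|>y\sigma)\le Cy^{-5/4}$. For $w=\sigma$, we have $\mathbb E\max(V+\sigma R^2)\le C\sigma$, where the maximum is over the geodesics from $p$ to $q$.*

*(c) $\|(L^+(p,q)-P(q))_+\|_*\le Cw$ and $\|(P(q)-L^-(p,q))_+\|_*\le C\sigma$.*

*Proof.* Apply Lemma 2.2 at a site where $\varrho=R$, and use (2.1). This gives $\hat H+wR^2/8\le CV+Cw+Z$. Adding Lemma 2.1 with $A=C+2$, we obtain for every path
$$\hat H+V+wR^2/16\le Y+CB,\qquad\|Y\|_*\le Cw.\tag{2.2}$$
For the weights $\omega\wedge w$ we have $B=0$, which proves the first half of (c).

Now take $w=\sigma$. Let $B_j$ be the sum of the weights exceeding $\sigma$ at sites with $0<t<N$ and $\varrho\le2^j$. There are at most $C2^j\sigma^2$ sites in this region, so $\mathbb EB_j\le C2^j\sigma$.

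The von Bahr–Esseen inequality [BE65] states that $\mathbb E|\sum X_i|^a\le2\sum\mathbb E|X_i|^a$ for independent centered variables and $1\le a\le2$. It gives $\mathbb E|B_j-\mathbb EB_j|^{7/4}\le C2^j\sigma^{7/4}$.

Sort the paths into the block $R\le1$ and the shells $2^{j-1}<R\le2^j$. For large $y$,
$$\mathbb Q\Big(\max_S(CB-\sigma R^2/32)>y\sigma\Big)\le C\sum_{j\ge0}\frac{2^j}{(4^j+y)^{7/4}}\le Cy^{-5/4}.$$
Hence every geodesic satisfies
$$L(p,q)-P(q)+V+\sigma R^2/32\le Y^*,\qquad\mathbb Q(Y^*>y\sigma)\le Cy^{-5/4}.\tag{2.3}$$

We prove (a). Suppose first that $N$ is even and $g(N)=\kappa_NN$, and take $v=0$. Then (2.3) gives $\mathbb E(V+\sigma R^2)\le C\sigma$ along a geodesic. Cut this geodesic at time $N/2$ by Lemma 2.2, and apply (2.1) at scale $N/2$. We get $\kappa_NN\le\kappa_{N/2}N+C\sigma$.

For general $N$, let $N'\le N$ be an even integer attaining the maximum in $\kappa_N$. Either $N'\le N/2$, or the previous case applies to $N'$. In both cases $\kappa_N-\kappa_{N/2}\le Cs$. By iteration,
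$$\kappa_N-\kappa_t\le Cs\,(1+\log(N/t))\qquad(\sqrt N\le t\le N).\tag{2.4}$$
In particular, $t(\kappa_N-\kappa_t)\le C\sigma$ for all $t\le N$.

Write $N=jN'+N''$ with $j\ge1$ and $0\le N''<N'$, so that $N''<N/2$. Superadditivity gives
$$\kappa_NN-g(N)\le C\sigma_N+\kappa_{N''}N''-g(N'').$$
Iterating this inequality proves (a), because $\sigma_t\asymp t(\log t)^{-1/4}$.

Since $\kappa v^4\le Cs$, part (a) and Lemma 1.4 give $G(q)\ge P(q)-C\sigma$. The expectation bound in (b) now follows from (2.3).

Let $u=\sigma/20$. Evaluating $L^u$ along a geodesic gives $\mathbb EL^u\ge G(q)-20\,\mathbb EV\ge P(q)-C\sigma$. Deleting the weights $\omega\ge u$ does not change $L^u$. Lemma 1.5 applied to $L^-$ therefore gives the second half of (c), and with it the lower tail in (b). ∎

**Proposition 2.4.** *Suppose $|v|\le\lambda^{-2/5}$. Let $p',q'$ range over the sites obtained by moving $p,q$ spatially by at most $4h$. Then*
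$$\Big\|\max_{p',q'}|L^\pm(p',q')-P(q'-p')|\Big\|_*\le Cw.$$

*Proof.* Here $P(q'-p')=\ell_v(q'-p')+O(\sigma)$, and $L^-\le L^+$. So it suffices to bound $L^-$ from below and $L^+$ from above in terms of $\ell_v$.

Let $p_1$ be a site nearest to the midpoint of $p$ and $q$. For $2\le j\le J$, let $p_j$ be a site at time $\lfloor2^{-j}N\rfloor$. Its displacement from the line $pq$ is chosen, up to one unit, as the multiple of $2^{-j}h$ nearest to the displacement of $p'$.

The pair $(p_{j+1},p_j)$ takes at most $C2^j$ values, and its slope is $v+O(s^2)$. Apply Proposition 2.3(c) at the scale of this pair, where the truncation level is lower than $\sigma/20$. Together with (2.4), this gives
$$\Big\|\max\big(\ell_v(p_j-p_{j+1})-L^-(p_{j+1},p_j)\big)_+\Big\|_*\le Cj2^{-j}\sigma.$$
The piece from $p'$ to $p_J$ has nonnegative energy, while $\ell_v(p_J-p')\le\sigma$. Do the same near $q'$ and concatenate. We obtain $\|\max(\ell_v-L^-)_+\|_*\le C\sigma$.

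For the upper bound, note that
$$L^+(p',q')\le L^+(-q,2q)-L^-(-q,p')-L^-(q',2q).$$
Apply the lower bound just proved to the last two terms. For the first, use (2.4) and Proposition 2.3(c) at scale $3N$ and level $3w$. ∎

## 3. The scaling limit of the modified passage time

From now on we assume (A), and $N$ is even. Let $\sigma$ be any sequence asymptotic to $\sigma_N$, and put $h=\sigma^2/N$. Then $\kappa h^2/(N\sigma)\to1$.

The *cell* of the site $(i,x)$ is $[\frac iN,\frac{i+1}N)\times[\frac xh,\frac{x+2}h)$. For $p\in\mathbb R^2$, let $p_N$ be the site whose cell contains $p$. Let $W(z)$ be the largest mark of $\Pi$ in the cell of $z$. Cells have area $2/\sigma^2$, so $\mathbb Q(W\le w)=\exp(-(\sigma w)^{-2})$. If $F$ is the distribution function of the weights, we may therefore take
$$\omega(z)=f(\sigma W(z)),\qquad f(y)=F^{-1}(e^{-1/y^2}).$$
The function $f$ is nondecreasing, and $f(y)\sim y$ as $y\to\infty$.

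For $\delta\in[0,1)$, the modified environment is
$$\omega^{(\delta)}=\omega\,\mathbf 1_{\{W\le\lambda^{-10}\text{ or }W\ge\delta\}}.$$
A superscript $(\delta)$ marks the quantities built from it, and $\delta=0$ gives the original environment. The rescaled passage time is
$$\mathcal L_N^\delta(p,q)=\frac{L^{(\delta)}(p_N,q_N)-|pq|\,g^{(\delta)}(N)}{\sigma}.$$
For each $p<q$ it is defined for all large $N$.

The deleted weights lie in $(y_0,2\sigma]$, where $y_0=\sigma\lambda^{-10}/2$. Integrating the counting bound (A.1) gives
$$0\le g(t)-g^{(\delta)}(t)\le C\min\{t\log\lambda,\ t^2/y_0\}.\tag{3.1}$$
Use the first bound for $t\ge\sqrt N$ and the second for $t<\sqrt N$. This shows that $g^{(\delta)}(t)/g(t)\to1$ uniformly in $t\ge2$ and in $\delta$. Thus the modified environments satisfy (B) with a common constant for large $N$. Section 2 applies to them, with scales asymptotic to $\kappa$, $\sigma$ and $h$.

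**Proposition 3.1.** *Fix $\delta\in(0,1)$ and $p<q$. Then $T_\delta(p,q)$ is integrable, and*
$$\mathcal L^\delta_N(p,q)\longrightarrow T_\delta(p,q)-|pq|\,\mathbb ET_\delta\quad\text{in }L^1.$$

*Proof.* Let $\omega^\circ=\omega\mathbf 1_{\{W\le\lambda^{-10}\}}$, with corresponding $L^\circ,G^\circ,g^\circ$. Fix a large integer $K$. As in (3.1), $g^\circ(t)\sim g(t)$ uniformly on $[2,KN]$.

We have $\omega^\circ\le N\lambda^{-10}$. So for $u=N\lambda^{-5}$, the variable $(L^\circ)^u$ lies between $(1-\lambda^{-5})L^\circ$ and $L^\circ$. Lemma 1.5 gives $\|L^\circ-G^\circ\|_*=O(N\lambda^{-4})$. Taking the maximum over all pairs of sites in $[-KN,KN]^2$ that are joined by a path,
$$\mathbb E\max|L^\circ-G^\circ|=O(N\lambda^{-3})=o(\sigma).\tag{3.2}$$

Next, $g^\circ(y)\ge c\kappa(y-\sqrt N)$ for $y\le KN$. Lemma 1.4 and superadditivity give
$$G^\circ(t,x)\le g^\circ(t)-g^\circ(x^2/2t)+C|x|\log\lambda+o(\sigma)\le g^\circ(t)+o(\sigma).$$
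Splitting a path at time $t$ and using (3.2), we obtain
$$g^\circ(t+t')=g^\circ(t)+g^\circ(t')+o(\sigma),$$
uniformly over even $t,t'$ with $t+t'\le KN$.

Put $\epsilon(t)=g^\circ(t)-t\,g^\circ(KN)/(KN)$. Both $\epsilon(2t)-2\epsilon(t)$ and $\epsilon(t)+\epsilon(KN-t)$ are $o(\sigma)$. Hence $2\max|\epsilon|\le\max|\epsilon|+o(\sigma)$. So $g^\circ(t)=\mu t+o(\sigma)$ on $[0,KN]$, where $\mu=g^\circ(N)/N\sim\kappa$. Lemma 1.4 and (3.2) now give
$$\sigma^{-1}\big(L^\circ(z_N,z'_N)-\mu N|zz'|\big)\longrightarrow-\mathrm{Ent}(z,z')\tag{3.3}$$
in probability, uniformly on compact subsets of $\{z<z'\}$.

Let $X_N=\sigma^{-1}(L^{(\delta)}(p_N,q_N)-\mu N|pq|)$. For a bounded rectangle $\mathcal B$, define $T^{\mathcal B}$ as $T_\delta(p,q)$, using only the finitely many points of mark at least $\delta$ in $\mathcal B$. By (3.3) and $f(y)\sim y$, we have $X_N\ge T^{\mathcal B}-o(1)$ in probability. The reverse inequality holds whenever a rescaled geodesic stays in $\mathcal B$.

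By Proposition 2.3(b), the probability of this last event is close to one for large $\mathcal B$, uniformly in $N$. It follows that $\mathbb Q(T_\delta(p,q)=T^{\mathcal B})\to1$ as $\mathcal B\uparrow\mathbb R^2$, and that $X_N\to T_\delta(p,q)$ in probability.

By Proposition 2.3, $\mathcal L_N^\delta(p,q)$ is uniformly integrable. It differs from the tight sequence $X_N$ by constants, which must therefore be bounded. So $X_N$ converges in $L^1$. Taking expectations for the pair $(o,\mathbf e)$ identifies the centering. ∎

## 4. Comparing the original and modified passage times

For $i=1,2$, let $N^i_k\to\infty$ and $0\le\delta^i_k\to0$. *Model $i$* is the environment with these parameters, and $\mathcal L^i_k$ is its rescaled passage time. Both models are built on the same $\Pi$. Put $\Delta_k=\mathcal L_k^1-\mathcal L^2_k$.

**Proposition 4.1.** *For all $p<q$, $\Delta_k(p,q)\to0$ in $L^1$.*

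It suffices to find a subsequence along which this holds. Below, $k\to\infty$ with all other parameters fixed, and we often omit $k$. In statements about one model, $N$ and $\sigma$ are those of that model. The numbers $\tau$ and $\rho$ are negative powers of $2$.

### 4.1 Truncation at a small level

A *hub* is a point of $\Pi$ with mark at least $\tau$. A path *visits* a hub if the hub lies in the cell of one of its interior sites. For large $k$, cells containing a hub have weight at least $\tau\sigma/2$, and all other cells have weight at most $2\tau\sigma$.

Let $\bar{\mathcal L}^i$ be $\mathcal L^i$ computed after erasing the hubs from $\Pi$, with the same centering.

**Lemma 4.2.** *Along a subsequence there are numbers $m^i(\tau)$ and $\nu(\rho)$ with the following properties. They hold for large $k$, uniformly on compact subsets of $\{p<q\}$, and $C$ depends neither on the compact set nor on $\tau$.*

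*(a) $\mathcal L^i(p,q)$ is uniformly integrable. If $|pq|\le\tau/4$, the probability that some geodesic from $p$ to $q$ visits a hub is at most $C|pq|/\tau$.*

*(b) If $|pq|\le6\tau$, then*
$$\xi^i(p,q):=\tau^{-1}\big|\bar{\mathcal L}^i(p,q)+\mathrm{Ent}(p,q)-m^i(\tau)|pq|\big|$$
*satisfies $\|\xi^i(p,q)\|_*\le C$. If also $|pq|\ge\tau/3$, the same holds for its supremum over spatial moves of $p$ and $q$ by at most $\tau$.*

*(c) For all $z$ and $v$, the average of $\mathbb E\Delta(z,z+(t,vt))$ over $t\in[\rho,2\rho]$ tends to $\nu(\rho)$.*

*Proof.* Part (a) follows from Proposition 2.3 at scale $|pq|N$, since a visited hub contributes at least $\tau\sigma/2$ to $V$.

For (b), the numbers $(\kappa^i_{\tau N}N-g^i(N))/\sigma$ are bounded in $k$ by Proposition 2.3(a). Let $m^i(\tau)$ be their limits along a diagonal subsequence. The passage time with the hubs erased lies between $L^-$ and $L^+$, taken at scale $|pq|N$ and level $w=8\tau\sigma$. Now apply Proposition 2.4. By (2.4), replacing $\kappa^i_{|pq|N}$ by $\kappa^i_{\tau N}$ costs at most $C\tau\sigma$.

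For (c), put $\phi^i(t)=(g^i(tN)-tg^i(N))/\sigma$. These functions are bounded on compact subsets of $(0,\infty)$, uniformly in $k$. With $\theta=(1-v^2h^2/N^2)^{1/2}$, Lemma 1.4 gives
$$\mathbb E\mathcal L^i(z,z+(t,vt))=\phi^i(\theta t)-tv^2/2+o(1).$$
Since $\theta\to1$, the averages of $\phi^i(\theta t)$ and $\phi^i(t)$ over $[\rho,2\rho]$ differ by $o(1)$. Let $\nu(\rho)$ be the limit of the average of $\phi^1-\phi^2$ along a further diagonal subsequence. ∎

The two models play symmetric roles, so they may be exchanged in what follows.

### 4.2 The skeleton of a geodesic

Fix $p<q$ and $\tau$ with $K:=|pq|/\tau\ge4$. Let $S$ be the leftmost geodesic of model 1 from $p$ to $q$. By Proposition 2.3(b), we can choose a bounded rectangle $\mathcal B$ and $\varepsilon_0\in(0,\tau)$ so that, for large $k$, the following event $\mathcal E$ has probability at least $1-e^{-K}$:

- the rescaled path $S$ stays in $\mathcal B$, at distance at least $10\tau$ from its boundary;
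- the times of $p$, $q$ and the hubs in $\mathcal B$ are $\varepsilon_0$-separated;
- the rescaled weights of the cells of these hubs differ between the two models by at most $\tau$ in total.

The *skeleton* $p=y_0<\dots<y_{n+1}=q$ consists of $p$, $q$, the hubs visited by $S$, and some *grid vertices*. There is one grid vertex at each time in $\tau\mathbb Z$ that lies between $p$ and $q$ and is at distance at least $\tau$ from the times of $p$, $q$ and the visited hubs. It is a point with that time in a cell of $S$.

Each segment $(y_j,y_{j+1})$ has duration $t_j\le3\tau$, so $n\ge1$. Also $t_j\ge\tau$ if one end is a grid vertex. Moving each grid vertex to the nearest point of $\tau\mathbb Z^2$ gives the *rounded skeleton* $(\bar y_j)$.

For $1\le j\le n$, let $\xi_j$ be the sum of $\xi^1+\xi^2$ over the three pairs among $\bar y_{j-1},\bar y_j,\bar y_{j+1}$. For a pair containing a grid vertex, we use the supremum in Lemma 4.2(b).

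Suppose also that each pair $y<y'$ is declared *closed* on some event with the following properties:

- it depends only on the points of $\Pi$ with times within $o(1)$ of the time interval of the pair;
- it is unaffected by adding hubs at $y$ or $y'$;
- its probability has upper limit at most $\zeta$.

Let $n_{\rm cl}$ be the number of closed segments of the rounded skeleton.

**Lemma 4.3.** *There is a constant $C_1$, and for each $A>0$ a number $\zeta(A)>0$, both independent of $p,q,\tau$, with the following property. If $\zeta\le\zeta(A)$, then for large $k$, with probability at least $1-2e^{-K}$, the event $\mathcal E$ holds and*
$$n+1+\sum_j\xi_j+An_{\rm cl}\le C_1K.$$

*Proof.* Let $w_j$ be the mark of $y_j$ if it is a hub, and $w_j=\tau$ otherwise. Let $v_j$ be the slope of $(y_j,y_{j+1})$. The cost of the bend at $y_j$ is
$$Q_j=\mathrm{Ent}(y_{j-1},y_j)+\mathrm{Ent}(y_j,y_{j+1})-\mathrm{Ent}(y_{j-1},y_{j+1})=\frac{t_{j-1}t_j(v_j-v_{j-1})^2}{2(t_{j-1}+t_j)}.$$
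Between consecutive vertices $S$ visits no hub, so its rescaled energy there is $\bar{\mathcal L}^1(y_j,y_{j+1})$. Since $S$ is optimal between $y_{j-1}$ and $y_{j+1}$, we get $Q_j\le2w_j+\tau\xi_j$ on $\mathcal E$.

Moving grid vertices by at most $\tau$ changes $\sqrt{Q_j}$ by at most $C\sqrt\tau$. So the rounded skeleton satisfies $\bar Q_j\le Cw_j(1+\xi_j)$. For $c\in(0,1)$, it follows that
$$\mathbf 1_{\mathcal E}\,e^{n+c\sum\xi_j+cAn_{\rm cl}}\le\sum_{\bar y}C^n\,e^{Cc\sum\xi_j+cAn_{\rm cl}}\prod_{j=1}^ne^{-c\bar Q_j/w_j}.\tag{4.1}$$
The sum is over all sequences of hubs and grid points in $\mathcal B$ that obey the duration constraints above and have $\varepsilon_0$-separated times.

Apply the Mecke formula. Adding the hubs of $\bar y$ changes neither the $\xi_j$ nor $n_{\rm cl}$. The variables attached to vertices in one residue class modulo $3$ depend on disjoint time intervals, so they are independent.

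Choose $c$ small, and then $\zeta(A)$ small. By Hölder's inequality and Lemma 4.2(b), the expectation of the first exponential on the right of (4.1) has upper limit at most $C^n$, with $C$ independent of $A$. It is also bounded by $C_A^n$ uniformly in $\bar y$, so Fatou's lemma applies to the integral over $\bar y$.

It remains to integrate the Gaussian factors. At a cost $C^n$, replace each spatial sum over $\tau\mathbb Z$ by $\tau^{-1}\int dx$. The map from the $n$ positions to the differences $v_j-v_{j-1}$ has Jacobian $|pq|/\prod_{j=0}^nt_j$ in absolute value. So the spatial integral is at most
$$C^n\frac{\sqrt{t_0t_n}}{|pq|}\prod_{j=1}^n\sqrt{w_j(t_{j-1}+t_j)}\le C^n\prod_{j=1}^n\sqrt{\tau w_j}.$$
Each grid vertex thus contributes a constant. Each hub contributes $C\int_\tau^\infty\sqrt{\tau w}\,w^{-3}dw\le C/\tau$, to be integrated over its time.

Summing over the sets of grid times and over the number $l$ of hubs, the expectation of (4.1) has upper limit at most
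$$C^K\sum_{l\ge0}\frac{(CK)^l}{l!}\le e^{CK}.$$
Markov's inequality completes the proof. ∎

### 4.3 The two optimal constants

Define
$$a^+=\inf\{a:\ \mathbb Q(\Delta_k(p,q)>a|pq|)\to0\text{ for all }p<q\},$$
$$a^-=\sup\{a:\ \mathbb Q(\Delta_k(p,q)<a|pq|)\to0\text{ for all }p<q\}.$$
Since $\Delta_k(o,\mathbf e)$ is centered and uniformly integrable, $a^-\le0\le a^+$.

**Lemma 4.4.** *The constants $a^\pm$ are finite.*

*Proof.* Put $m=m^1-m^2$, and use Lemma 4.3 with no closed pairs. In model 2, consider a path through the skeleton of $S$. The entropy terms cancel between the two models, and each grid vertex has rescaled weight at most $2\tau$ in model 1. So with probability at least $1-2e^{-K}$,
$$\Delta(p,q)\le m(\tau)|pq|+\tau\sum_j\xi_j+2\tau n+\tau\le(m(\tau)+C)|pq|.$$
Letting $\tau\to0$ gives $a^+\le\liminf_{\tau\to0}m(\tau)+C$. By symmetry, $a^-\ge\limsup_{\tau\to0}m(\tau)-C$. Together with $a^-\le0\le a^+$, this yields $|a^\pm|\le2C$. ∎

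**Lemma 4.5.** *We have $a^+=a^-$.*

*Proof.* Suppose $b=a^+-a^->0$. After exchanging the models if necessary, there are arbitrarily small $\rho$ with
$$\nu(\rho)\le\frac{3\rho}2\cdot\frac{a^++a^-}2 .$$
We use only such $\rho$. Define the deficit
$$D(z,z')=a^+|zz'|-\Delta(z,z').$$
For each pair, its distance from the interval $[0,b|zz'|]$ tends to zero in $L^1$.

Let $z'=z+(t,vt)$ with $t$ uniform on $[\rho,2\rho]$. By Lemma 4.2(c), the mean deficit is at least $3b\rho/4-o(1)$. Since $b|zz'|\le2b\rho$, for all $z$ and $v$ we have
$$D(z,z')\ge b\rho/4\quad\text{with probability at least }1/4-o(1).\tag{4.2}$$

*Step 1: good pairs near a fixed segment.* Let $c_1=1/(2C_1)$, $A=12C_1$ and $\zeta=\zeta(A)$. Put $\tau=\Lambda\rho$, where $\Lambda$ is a large power of $2$.

Consider a pair $y<y'$ of slope $v$ and duration in $[c_1\tau,3\tau]$. The middle third of its time interval contains $n_0=\lfloor c_1\Lambda/12\rfloor$ disjoint intervals of length $4\rho$. Draw a *trial pair* as follows. Choose one of these intervals uniformly. Choose $z$ uniformly among the points with time in its first quarter and within spatial distance $\rho$ of the chord $yy'$. Finally, set $z'=z+(t,v't)$ with $(t,v')$ uniform on $[\rho,2\rho]\times[v-1,v+1]$. The law of $(z,z')$ has density at most $\rho^{-4}$.

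Call the trial pair *good* if:

1. $D(z,z')\ge b\rho/4$;
2. no geodesic of model 1 from $z$ to $z'$ visits a hub;
3. we have
$$\bar{\mathcal L}^1(y,z)+\bar{\mathcal L}^1(z,z')+\bar{\mathcal L}^1(z',y')\ge\bar{\mathcal L}^1(y,y')-M\tau,$$
and, if $|yy'|\ge\tau$, this remains true after any spatial moves of $y,y'$ by at most $\tau$.

Declare $(y,y')$ closed if, given $\Pi$, the proportion of good trial pairs is below $1/20$. Pairs of other durations are never closed.

The proportion of trial pairs satisfying conditions 1 and 2 is an average of $n_0$ independent variables with values in $[0,1]$. By (4.2) and Lemma 4.2(a), their means are at least $1/5$ when $\Lambda$ and $k$ are large. By Chebyshev's inequality, the average is below $1/10$ with probability at most $100/n_0$.

In condition 3, all slopes are $v+O(1)$, so the entropy terms on the two sides differ by at most $C\tau$. By Lemma 4.2(b) and Markov's inequality, the proportion of pairs violating condition 3 exceeds $1/20$ with probability at most $Ce^{-M/C}$.

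We fix $\Lambda$ and $M$ so that these two probabilities sum to at most $\zeta$. Then Lemma 4.3 applies. Neither constant depends on $p$, $q$ or $\tau$.

*Step 2: forcing the geodesic.* Fix $p<q$, and work on the event in Lemma 4.3. Segments shorter than $c_1\tau$ cover at most half of the time, so at least $K/6$ segments have duration at least $c_1\tau$. At most $K/12$ of them are closed. The good pairs of the remaining ones form a set of Lebesgue measure at least $K\rho^4/240$.

Take such a pair $(z,z')$, and add points at $z$ and $z'$ with marks in $[2M\tau,3M\tau]$. In model 1, the new weights $\tilde\omega,\tilde\omega'$ of their cells exceed $M\tau\sigma$. Let $L$ be the old passage time from $p$ to $q$.

By condition 3, rerouting one segment of $S$ through both cells gives energy at least $L-M\tau\sigma+\tilde\omega+\tilde\omega'$. A path that misses one of the two cells has energy at most $L+\max\{\tilde\omega,\tilde\omega'\}$, which is strictly smaller. So every new geodesic visits both added points.

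Conditions 1 and 2 still hold after the addition, because endpoints are omitted from energies. Moreover, $\mathcal L^1(p,q)$ does not decrease and $\mathcal L^2(p,q)$ increases by at most $8M\tau$. Thus $D(p,q)$ increases by at most $8M\tau$.

Let $\mathcal N$ count the pairs of hubs $z<z'$ in $\mathcal B$ such that $S$ visits both, $S$ visits no hub strictly between their cells, and $D(z,z')\ge b\rho/4$. The marks in $[2M\tau,3M\tau]$ have intensity $5/(72M^2\tau^2)$. For every $a>0$, the Mecke formula gives
$$\mathbb E\big[\mathcal N;\ D(p,q)\le a|pq|+8M\tau\big]\ge\eta K\big(\mathbb Q(D(p,q)\le a|pq|)-2e^{-K}\big),\tag{4.3}$$
where $\eta>0$ depends only on $\Lambda$ and $M$.

*Step 3: adding up the deficits.* Cut $S$ at the hubs of $\mathcal B$ that it visits. This decomposes $\mathcal L^1(p,q)$ exactly, and the same cutting points give a lower bound for $\mathcal L^2(p,q)$. The rescaled weights of the hubs agree in the two models up to $o(1)$. Hence $D(p,q)$ is at least the sum of the deficits of the pieces, up to $o(1)$ in probability.

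By the Mecke formula and bounded convergence, the deficits of all pairs among $p$, $q$ and the hubs in $\mathcal B$ are simultaneously at least $-o(1)$ in probability. Therefore $D(p,q)\ge\mathcal Nb\rho/4-o(1)$ in probability.

The variable $\mathcal N$ is bounded by the square of the number of hubs in $\mathcal B$, which is integrable and does not depend on $k$. So the left side of (4.3) is at most
$$\frac{4\Lambda}b(aK+8M)\,\mathbb Q\big(D(p,q)\le a|pq|+8M\tau\big)+o(1).\tag{4.4}$$

Put $\varepsilon=\eta b/(8\Lambda)$. By the definition of $a^+$, there are $p<q$ with $\limsup_k\mathbb Q(D(p,q)<\varepsilon|pq|/2)>0$. Pass to a subsequence that realizes this upper limit and along which $D(p,q)/|pq|$ converges in law. Choose a continuity point $a\in(\varepsilon/2,\varepsilon)$ of the limit law, and let $\pi>0$ be the mass of $(-\infty,a]$.

In (4.3) and (4.4), let $k\to\infty$, divide by $K$, and let $\tau\to0$. We obtain
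$$\eta\pi\le\frac{4\Lambda a}{b}\,\pi<\frac{\eta\pi}2,$$
a contradiction. ∎

Thus $a^+=a^-=0$, so $\Delta_k(p,q)\to0$ in probability. Uniform integrability completes the proof of Proposition 4.1.

## 5. Proof of Theorems 1.1 and 1.2

Write $\tilde T_\delta(p,q)=T_\delta(p,q)-|pq|\,\mathbb ET_\delta$.

*Convergence.* Take arbitrary sequences $N_k\to\infty$ and $\delta_k\downarrow0$. By Proposition 3.1, we can choose $N_k'\to\infty$ so that $\mathcal L^{\delta_k}_{N'_k}(p,q)-\tilde T_{\delta_k}(p,q)\to0$ in $L^1$. Proposition 4.1 then gives $\mathcal L^0_{N_k}(p,q)-\tilde T_{\delta_k}(p,q)\to0$ in $L^1$. Since the sequences were arbitrary,
$$\lim_{N\to\infty,\ \delta\downarrow0}\mathbb E\big|\mathcal L_N^0(p,q)-\tilde T_\delta(p,q)\big|=0.\tag{5.1}$$
So both families are Cauchy in $L^1$, and they have the same limit $\mathcal T(p,q)$.

*Scaling.* The law of $\Pi$ is invariant under translations, shears, and the maps $(t,x,w)\mapsto(rt,rx,rw)$. With $t=|pq|$, this gives
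$$T_\delta(p,q)\overset d=t\,T_{\delta/t}-\mathrm{Ent}(p,q).\tag{5.2}$$
Hence $\mathbb ET_{\delta/t}-\mathbb ET_\delta$ converges as $\delta\downarrow0$ for every $t>0$. The limit is nondecreasing in $t$ and additive in $\log t$, so it equals $\gamma\log t$ for some $\gamma\ge0$. This gives the identity in law in Theorem 1.1. Summing over dyadic scales gives $\mathbb ET_\delta/\log(1/\delta)\to\gamma$.

*Normalization.* Put $k_N=g(N)/N$, so that $k_N\sim\kappa_N$ by Proposition 2.3(a). Taking expectations in (5.1) for the pair $(o,(2,0))$ gives
$$k_{2N}-k_N=(\gamma\log2+o(1))\,k_N^{-1/3}.$$
Therefore $k_{2N}^{4/3}-k_N^{4/3}\to\frac43\gamma\log2$. Sum along powers of two and use the monotonicity of $\kappa_N$. We get $\kappa_N^{4/3}/\log N\to\frac43\gamma$.

Condition (B) forces $\gamma>0$, and so $\sigma_N\sim N/b_N$. We may thus take $\sigma=N/b_N$ and $h=N/b_N^2$ in Section 3. With this choice, (5.1) proves Theorem 1.2.

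*The tail.* Let $y\ge1$ and $z\in[\frac13,\frac23]\times[0,\sqrt y]$. By (5.2),
$$\mathbb E|\tilde T_\delta(o,z)+\tilde T_\delta(z,\mathbf e)|\le C_2y$$
uniformly in $z$ and in small $\delta$. The number of points of $\Pi$ in this rectangle with mark above $(2C_2+2)y$ is Poisson with mean $m_y\asymp y^{-3/2}$.

Let $X$ count those points for which $\tilde T_\delta(o,z)+\tilde T_\delta(z,\mathbf e)\ge-2C_2y$. The Mecke formula and Markov's inequality give $\mathbb EX\ge m_y/2$, while $\mathbb EX^2\le m_y+m_y^2$. Hence $\mathbb Q(X>0)\ge cy^{-3/2}$. On this event $\tilde T_\delta(o,\mathbf e)\ge2y$. Letting $\delta\downarrow0$ completes the proof of Theorem 1.1. ∎

## Appendix A. Proof of Lemma 1.4

Rotate the lattice so that paths go up and right. A *chain* is a subset of such a path. Let $\Gamma(a,b)$ be the expected maximal weight of a chain in a rectangle with $\lfloor a\rfloor$ columns and $\lfloor b\rfloor$ rows. Then
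$$G(t,x)=\Gamma\big(\tfrac{t+x}2+1,\tfrac{t-x}2+1\big)-2\,\mathbb E\omega.$$

An $n\times n$ box contains at most $\binom{n+k}k^2$ chains of $k$ sites, and none if $k>2n$. So it contains a chain of $k$ weights above $y$ with probability at most $(Cn/(ky))^{2k}$. The maximal length $n_y$ of such a chain therefore satisfies
$$\mathbb En_y\le C\min\{n,\ n/y,\ n^2/y^2\}.\tag{A.1}$$

The function $\Gamma$ is nondecreasing. Keeping a uniformly chosen set of $a'$ of the $a$ columns shows, for integers $a'\le a$, that
$$\Gamma(a',b)\ge(a'/a)\,\Gamma(a,b).\tag{A.2}$$
The same holds for rows. This gives $g(t+2)-g(t)\le C\lambda$.

The other claims are trivial for $t\le\sqrt N$, so assume $t>\sqrt N$. Put $m=\lceil\lambda^2\rceil$ and $\theta=1+1/m$. For $a,b\asymp t$ we claim that
$$\Gamma(a,b)\le\Gamma(a/\theta,b\theta)+Ct\,\frac{\log m}m.\tag{A.3}$$

Tile $\mathbb Z^2$ by blocks with $m+1$ columns and $m$ rows, using an independent uniform horizontal offset. In each block, remove the last column and lay it on top as a new row. This defines a bijection onto a tiling by blocks with $m$ columns and $m+1$ rows. The transported weights are again i.i.d., and our rectangle is mapped into one with sides $a/\theta+O(m)$ and $b\theta+O(m)$. A given site is *moved*, meaning that it lies in a last column, with probability $1/(m+1)$.

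Fix a maximizing chain. For a site $z$ on it, let $R_z$ be the total weight of the other sites of the chain whose row or column is within $m$ of that of $z$. For each moved $z$, discard $z$ if $\omega(z)\le R_z$, and otherwise discard those other sites.

A surviving moved site shares no row or column of blocks with another survivor. The bijection preserves the order of unmoved sites. So the image of the survivors is a chain, and the expected loss is at most
$$\frac1{m+1}\,\mathbb E\sum_z\min\{\omega(z),R_z\}.$$

To bound the sum, treat rows and columns separately. Take two partitions into horizontal strips of height $6m$, offset from each other by $3m$. The rows within $m$ of any site lie in a single strip of one of these partitions.

The contribution of a strip is at most twice the weight of the chain in it, with its largest weight left out. That weight equals $\int_0^\infty(k_y-1)_+\,dy$, where $k_y$ counts the weights above $y$ on the chain in that strip.

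The sum of $(k_y-1)_+$ over the strips is at most $n_y$. It is also at most twice the maximal number of successive disjoint pairs of weights above $y$ along a chain, each pair lying in one strip. With $n=\lceil\max\{a,b\}\rceil$, the probability that $k$ such pairs exist is at most
$$\binom{n+2k}{2k}\binom{n+k}k(6m)^k(C_0y^{-2})^{2k}\le\Big(\frac{Cn^3m}{k^3y^4}\Big)^k.$$
So the expected maximal number is at most $Cnm^{1/3}y^{-4/3}$. Use this for $y>m$, and (A.1) for $y\le m$. We obtain
$$\mathbb E\sum_z\min\{\omega(z),R_z\}\le Ct\log m.$$
By (A.2), the $O(m)$ errors in the side lengths are negligible. This proves (A.3), and the reverse inequality follows by exchanging rows and columns.

Now let $b\le a\le21b$ with $a\asymp t$. After at most $Cm(a-b)/t$ applications of (A.3), the two sides agree up to a factor $1+O(1/m)$. With (A.2), this gives
$$|\Gamma(a,b)-g(2\sqrt{ab})|\le C\big((a-b)\log\lambda+t/\lambda\big).$$
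This proves the lemma for $|x|\le0.9t$. For larger $|x|$, we have $G(t,x)\le\Gamma(t+1,t/20+1)\le g(t/2)+Ct\log\lambda$. ∎

## Appendix B. Proof of Lemma 1.5

For an event $\mathcal A$ in a finite product of probability spaces, Talagrand's convex distance is
$$d(\omega,\mathcal A)=\sup_{a\ge0,\ \|a\|_2=1}\ \inf_{\omega'\in\mathcal A}\sum_za_z\mathbf 1_{\{\omega(z)\ne\omega'(z)\}}.$$
It satisfies $\mathbb Q(\mathcal A)\,\mathbb Ee^{d^2/4}\le1$ [Tal95, Theorem 4.1.1].

Take $\mathcal A=\{L\le l\}$. Let $I$ be the set of interior sites with $\omega<u$ on a path that attains $L^u$, and choose $a$ proportional to $\omega\mathbf 1_I$. Then
$$\sum_I\omega\le l+d\Big(\sum_I\omega^2\Big)^{1/2}\le l+\sum_I\frac{\omega^2}u+\frac{ud^2}4.$$
Thus $L^u\le l+ud^2/4$.

With $b=u\log\mathbb Ee^{L^u/u}$, we obtain $\mathbb Q(L\le l)\le e^{(l-b)/u}$ for every $l$. Integrating gives $b\le\mathbb EL+u$, which is the first claim. Jensen's inequality gives $b\ge\mathbb EL^u$, which yields the second. ∎
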